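\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\agents}{\mathcal{A}}
\newcommand{\items}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\spn}{\operatorname{span}}

\title{Subpolynomial Efficiency Loss for Strategyproof\\ and Envy-Free Random Assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
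In the random assignment problem, $n$ items are matched to $n$ agents by a lottery, without money. The known mechanisms that are strategyproof, envy-free, and assign every agent are barely better than a uniformly random matching: they can leave all agents a factor $\Omega(n)$ below what is jointly achievable. Impossibility theorems for ordinal mechanisms suggest that this loss might be inherent.

We show that it is not. With cardinal reports, there is a mechanism that is exactly strategyproof, exactly envy-free, always outputs a lottery over perfect matchings, and approximates the maximum Nash welfare within a factor $\ee^{O(\sqrt{\ln n})}=n^{o(1)}$. The same factor bounds its distance from Pareto efficiency.

The efficiency proof relies on the item-by-item bound that Garg, Tao, and V\'egh used to analyze the Probabilistic Serial mechanism, which we apply to a system of prices. The main work is to clear the resulting market without creating envy. For this we draw the supply from a birth process and choose the traded bundles using the Upper Bound Theorem for polytopes.
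\end{abstract}

\section{Introduction}
We study how to match a set $\agents$ of $n$ agents to a set $\items$ of $n$ items when no money may change hands. Agent $i$ has a private utility $u_{ij}\ge0$ for item $j$, positive for at least one item. A \emph{random assignment} is a doubly stochastic matrix $x$, in which $x_{ij}$ is the probability that $i$ receives $j$. Every such matrix arises from a lottery over perfect matchings. Agent $i$ values row $x_k$ at $u_i(x_k)=\sum_j u_{ij}x_{kj}$.

A \emph{mechanism} maps reported utilities to a random assignment. It is \emph{strategyproof} if no agent can raise her expected utility by misreporting, whatever the others report. It is \emph{envy-free} if $u_i(x_i)\ge u_i(x_k)$ for all agents $i,k$. Following Immorlica, Lucier, Weyl, and Mollner~\cite{ILWM17}, $x$ is \emph{$\gamma$-Pareto efficient} if no assignment gives every agent at least $\gamma$ times her utility in $x$, and some agent more. A stronger requirement is that $x$ \emph{$\gamma$-approximates the maximum Nash welfare}: no assignment makes $\prod_i u_i(x_i)^{1/n}$ more than $\gamma$ times larger.

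Either of strategyproofness and envy-freeness is compatible with efficiency. Serial dictatorship has the first, and the pseudo-market of Hylland and Zeckhauser~\cite{HZ79} has the second. Zhou~\cite{Zhou90} proved Gale's conjecture that for $n\ge3$ no strategyproof and Pareto efficient mechanism treats equal agents equally. So a mechanism with both properties must lose some efficiency. Recently, Garg, Tao, and V\'egh~\cite{GTV25} showed that the Probabilistic Serial (PS) mechanism~\cite{BM01}, which is envy-free but manipulable, loses a factor of at most $\ln n+1$.

\subsection{Efficiency bounds for strategyproof and envy-free mechanisms}
Equal division, $x_{ij}=1/n$, is strategyproof and envy-free, and it loses a factor $n$. Shende and Purohit~\cite{SP20} asked whether a mechanism with both properties can be more efficient. They found a family of \emph{pairwise exchange} mechanisms that are, but these never give an item to an agent with probability above $2/n$. Basteck and Ehlers~\cite{BE23} proved that this threshold is a barrier for ordinal mechanisms that assign every agent. Even when all agents have distinct favorite items, no such mechanism can promise each agent her favorite with probability above $2/n$. The mechanism with which they match this bound also has all entries at most $2/n$.

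If each agent values only one item and these items are distinct, all of these mechanisms lose a factor of at least $n/2$. The known cardinal mechanisms with better guarantees give up something else. Those of Cole, Gkatzelis, and Goel~\cite{CGG13} leave agents unassigned. The mechanism of Abebe, Cole, Gkatzelis, and Hartline~\cite{ACGH20} has no envy guarantee. Maximizing Nash welfare is envy-free and strategyproof only up to a factor of two~\cite{TV24}. To our knowledge, it was open whether any strategyproof and envy-free mechanism for this problem loses $o(n)$. We show that the loss can be made smaller than every power of $n$.

\begin{theorem}\label{thm:main}
For every $n$, there is a strategyproof and envy-free mechanism for the random assignment problem that approximates the maximum Nash welfare within a factor $\ee^{O(\sqrt{\ln n})}$. It is also $\ee^{O(\sqrt{\ln n})}$-Pareto efficient.
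\end{theorem}

Both properties hold exactly and for all utility profiles, and every agent is assigned with probability one. The theorem is an existence result. The constant in the exponent is large, and we make no claim about running time. Whether a constant factor is possible remains open.

\paragraph{Item bounds and prices}
The analysis of PS in~\cite{GTV25} attaches a number $P_j$ to each item, such that no agent values $j$ at more than $P_j$ times her own utility. The average of these numbers then bounds the loss (Lemma~\ref{lem:cert}). In our market, prices play this role: an agent who asks for item $j$ receives a $1/P_j$ share of it. At the least feasible prices, this rule is strategyproof and envy-free. If agents may stay unassigned, it loses only a factor of two (Proposition~\ref{prop:two}).

To assign everyone, we start from equal division and let some agents sell to the others. This creates envy. When $i$ buys and $\ell$ sells, the trade imposed on $\ell$ depends on the report of $i$. Agent $i$ may prefer it to the trade imposed on her when the roles are reversed. Mixing with equal division shrinks this envy but does not remove it. We remove it in three steps.
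\begin{enumerate}[(1)]
\item We randomize the supply so that the expected sales of each good are the expectation of a slowly increasing function of its price.
\item We set a few agents aside and trade only bundles that are worth zero to all of them. With overwhelming probability, a constant fraction of the agents is then willing to sell each bundle. The envy of a willing seller is outweighed by the margin she enjoys when both agents are buyers.
\item A small second trade covers the rare events in which this argument fails.
\end{enumerate}

\subsection{Further related literature}
With deterministic supply, the market of Section~\ref{sec:market} is the Strong Demand Matching mechanism of~\cite{CGG13}, which was designed for divisible goods in high demand. After taking logarithms, it is the minimum-price Walrasian rule, whose incentive properties are due to Leonard~\cite{Leo83} and Demange and Gale~\cite{DG85}. Lemma~\ref{lem:hall} is a form of the characterization of minimum prices by Mishra and Talman~\cite{MT10}. We include proofs because we need several variants.

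Letting excluded agents absorb an imbalance goes back to Green and Laffont~\cite{GL79}. It was used for matching in~\cite{ACGH20}, where each agent gets a $2^{-O(\sqrt{\log n})}$ fraction of her Nash bargaining utility. Our second trade is a variant of pairwise exchange~\cite{SP20}. The counting in Lemma~\ref{lem:goods} follows Clarkson and Shor~\cite{CS89}, and the use of Cauchy vectors to measure $\ell_1$-norms is from Indyk~\cite{Ind06}.

Further ordinal impossibility results appear in~\cite{BM01,Nes17}. Among recent work, random serial dictatorship was shown to be $\sqrt2$-envy-free~\cite{CDL26}. Echenique, Erlanson, and Vakarova~\cite{EEV26} obtain approximate envy-freeness and approximate incentive compatibility in large economies. Without matching constraints, Ma, Tao, and Wang~\cite{MTW26} combine strategyproofness and envy-freeness with a constant fraction of the maximin share.

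\section{Markets with prices paid in probability}\label{sec:market}
\subsection{Model and preliminaries}
We write $t^+=\max\{t,0\}$ and $t^-=\max\{-t,0\}$. The $j$-th unit vector is $\chi_j$, and $\one$ is the all-ones vector. All our efficiency bounds use the following argument from~\cite{GTV25}.

\begin{lemma}\label{lem:cert}
Suppose that $u_{ij}\le P_j\,u_i(x_i)$ for all $i$ and $j$, and that $\sum_{i,j}P_jy_{ij}\le\gamma n$ for every feasible assignment $y$. Then $x$ $\gamma$-approximates the maximum Nash welfare and is $\gamma$-Pareto efficient.
\end{lemma}
\begin{proof}
We have $\frac1n\sum_i u_i(y_i)/u_i(x_i)\le\frac1n\sum_{i,j}P_jy_{ij}\le\gamma$. This gives Pareto efficiency directly, and the Nash welfare bound by the AM--GM inequality.
\end{proof}

\paragraph{The slot market}
There are at most $n$ \emph{buyers}, and one \emph{good} for each $j\in\items$. Buyer $i$ has a real value $\alpha_{ij}$ for good $j$. Buyers with no positive value receive nothing and are ignored. Good $j$ has \emph{slots} with costs $0<c_{j,1}\le c_{j,2}\le\cdots$ tending to infinity. Let $N_j(p)$ count its slots of cost at most $p$, and let $N^<_j(p)$ count those of cost less than $p$.

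A price vector $q\ge0$ is \emph{admissible} if each buyer $i$ can be \emph{seated} at a good $\sigma(i)$ with $\alpha_{i\sigma(i)}>0$ so that
\[
\alpha_{ij}\,q_{\sigma(i)}\le\alpha_{i\sigma(i)}\,q_j\quad\text{for all }i,j,
\qquad\text{and}\qquad
t_j:=|\sigma^{-1}(j)|\le N_j(q_j)\quad\text{for all }j.
\]
A buyer seated at $j$ receives $1/q_j$ units of it. Only goods that nobody values positively can have price zero. Buyer $i$ \emph{demands} the positively valued goods that maximize $\alpha_{ij}/q_j$, and this maximum is her \emph{utility}. She is seated at a good she demands, so no buyer envies another. We will repeatedly use the following fact.
\begin{equation}\label{eq:star}
\text{\parbox{0.8\textwidth}{If $A=\{j:q'_j<q_j\}$, then a buyer who demands a good of $A$ at prices $q$ demands only goods of $A$ at prices $q'$.}}
\end{equation}

\begin{lemma}\label{lem:hall}
There is a least admissible price vector $q$. For every nonempty set $A$ of goods with positive prices, more than $\sum_{j\in A}N_j^<(q_j)$ buyers demand a good of $A$ at $q$. In particular, $q_j\le c_{j,n}$.
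\end{lemma}
\begin{proof}
Let $q$ and $q'$ be admissible. Give each buyer the better of her two bundles, choosing the first in a tie. Those taking the first bundle sit at goods with $q_j\le q'_j$, and the others sit at goods with $q'_j<q_j$. Hence $\min\{q,q'\}$ is admissible. The admissible vectors form a nonempty closed set, so a least one exists.

Suppose the second statement fails, and let $A$ be an inclusion-minimal counterexample. Let $B$ be the set of buyers who demand a good of $A$. Consider a nonempty $B'\subseteq B$, and let $A'$ be the goods of $A$ that its members demand. If $|B'|>\sum_{j\in A'}N_j^<(q_j)$, then $A\setminus A'$ is a smaller counterexample. So by Hall's theorem, all of $B$ can be seated at demanded goods of $A$ using slots that cost strictly less than the price. Lowering the prices on $A$ by a common factor close to one now keeps them admissible, a contradiction.
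\end{proof}

The \emph{slot market} uses the least admissible prices and the lexicographically first admissible seating at these prices.

We often compare two markets with the same slots. Let $R$ be a set of buyers, and name two further buyers by their value vectors $\alpha$ and $\beta$. For the rest of this section, $q$ denotes the prices for $R+\alpha$, $q'$ the prices for $R+\beta$, and $U$ the utility of $\alpha$ at $q$.

\begin{lemma}\label{lem:compare}
\begin{enumerate}[(i)]
\item Buyer $\alpha$ values the bundle of $\beta$ in the market $R+\beta$ at most $U$. Hence the slot market is strategyproof.
\item If $q_j>q'_j$ and $\alpha$ does not demand $j$ at $q$, then she demands at $q$ a good $k$ with $c_{k,1}\le q'_k$ and $q'_k/q_k\le q'_j/q_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise $\beta$ is seated in $A=\{j:q'_j<q_j\}$. By Lemma~\ref{lem:hall} and~\eqref{eq:star}, counting $\beta$ in place of $\alpha$, more than $\sum_{j\in A}N_j^<(q_j)\ge\sum_{j\in A}N_j(q'_j)$ buyers sit in $A$ at $q'$. This is impossible.

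(ii) Let $A_1$ consist of the goods $k$ with $q_k>0$ and $q'_k/q_k\le q'_j/q_j$. Let $A\ni j$ consist of the goods of $A_1$ that $\alpha$ does not demand at $q$. If the statement fails, then no good of $A_1\setminus A$ has a slot available at $q'$. A member of $R$ who demands a good of $A$ at $q$ demands only goods of $A_1$ at $q'$, so she is seated in $A$. Lemma~\ref{lem:hall} gives the same contradiction as before.
\end{proof}

\subsection{Random assignment with unassigned agents}
We first illustrate Lemma~\ref{lem:cert} in the easier model where rows and columns may sum to less than one. The mechanism and its incentive properties are from~\cite{CGG13}. Only the efficiency bound is added here.

\begin{proposition}\label{prop:two}
With $\alpha_{ij}=u_{ij}$ and $c_{j,r}=r$, the slot market gives a feasible partial assignment that $2$-approximates the maximum Nash welfare.
\end{proposition}
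\begin{proof}
Occupied goods satisfy $q_j\ge t_j\ge1$, which gives feasibility. We have $u_{ij}\le q_ju_i(x_i)$ and $q_j\le1+N_j^<(q_j)$. By Lemma~\ref{lem:hall}, $\sum_jN_j^<(q_j)\le n$. So $\sum_{i,j}q_jy_{ij}\le2n$ for every feasible $y$.
\end{proof}

\begin{example}
Take two agents with utilities $(3,2)$ and $(5,1)$. The least prices are $(3/2,1)$. The first agent gets item~2, and the second gets item~1 with probability $2/3$. Giving the remaining third of item~1 to the second agent would make the first agent envious.
\end{example}

\subsection{Random slots}\label{sec:slots}
Fix $\lambda\ge8$, $\varepsilon\in(0,1)$, and \emph{floors} $f_j\ge1$. Define
\[
\mu_j(p)=\varepsilon p\,\min\{1,(p/f_j)^\lambda\},
\qquad
\varphi_j(p)=\int_0^p\frac{\mu_j(x)}{x^2}\,dx .
\]
Then $0\le\varphi_j'(p)\le\min\{1,\varepsilon/p\}$. Independently for each good, let $N_j(p)$ be a counting process in the variable $p>0$ that starts at zero and jumps at rate $(N_j(p)+\mu_j(p))/p$. Its jump times are the slot costs. We write $\omega$ for the whole configuration of slots.

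This is a birth process with immigration~\cite{Ken48}. \emph{Founders} arrive as a Poisson process of intensity $\mu_j(p)/p$, and each slot begets new slots at rate $1/p$. The family of a founder at $x$ has, at price $p\ge x$, a geometric size with mean $p/x$.

Condition on the slots of all goods other than $j$. The event $q_j\le p$ says that some admissible vector has $j$-th coordinate at most $p$. It therefore depends only on the slots of $j$ that cost at most $p$. So $q_j$ is a stopping time for $N_j$, and the slots of $j$ up to $q_j$ determine the whole market outcome.

\begin{lemma}\label{lem:sales}
The expected amount of good $j$ sold is $\E[\varphi_j(q_j)]$. Moreover, $\E\sum_jq_j\le\sum_jf_j+n/\varepsilon$.
\end{lemma}
\begin{proof}
We first show that $t_j=N_j(q_j)$ almost surely. Join two goods if some buyer demands both, and let $A$ be a connected component of goods with positive prices. The price ratios within $A$ lie in a finite set determined by the values. So almost surely at most one slot in $A$ costs exactly the price of its good. With Lemma~\ref{lem:hall}, this gives
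\[
\sum_{j\in A}t_j\ \ge\ 1+\sum_{j\in A}N_j^<(q_j)\ \ge\ \sum_{j\in A}N_j(q_j).
\]
Hence all available slots are filled.

The processes $N_j(p)/p-\varphi_j(p)$ and $N_j(p)-\int_0^p(N_j(x)+\mu_j(x))\,dx/x$ are martingales with mean zero. Up to $q_j$ we have $N_j(p)\le n$ and $N_j(p)/p\le n/c_{j,1}$, which is integrable. The subtracted terms are increasing, so optional stopping applies. The first martingale gives the formula for the amount sold. The second gives $\E t_j\ge\varepsilon\,\E(q_j-f_j)^+$, and we sum over $j$.
\end{proof}

The next lemma is the main estimate. If $\alpha$ raises the price of a good she dislikes by more than $\beta$ does, then she prefers her own bundle to that of $\beta$ by a comparable margin when both are present.

Assume that $\alpha$ has a positive entry. In the market $R+\alpha+\beta$, let $M\ge0$ be the utility of $\alpha$ minus her value for the bundle of $\beta$. Put
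\[
\hat q_j=\max\{q'_j,c_{j,1}\},\qquad V=\max_j\alpha_j/\hat q_j,\qquad G=(V-U)^+ .
\]

\begin{lemma}\label{lem:margin}
\begin{enumerate}[(i)]
\item If $\alpha_j\le0$, then $\varphi_j(q_j)-\varphi_j(q'_j)\le\varepsilon G/U$.
\item $\E G\le(2\lambda+5)\,\E M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume $q_j>q'_j$. The good $k$ from Lemma~\ref{lem:compare}(ii) shows that $q'_j>0$ and $V\ge\alpha_k/q'_k\ge Uq_j/q'_j$. Hence $\varphi_j(q_j)-\varphi_j(q'_j)\le\varepsilon\ln(q_j/q'_j)\le\varepsilon G/U$.

(ii) Let $k=k(\omega)$ be the first good attaining $V$. Call $\omega$ \emph{crowded} if $c_{k,1}\le q'_k$. In that case, obtain $\omega'$ by adding to good $k$ a slot of any cost $x<q'_k$. Otherwise let $\omega'=\omega$. Let $q''$ be the prices for $R+\alpha+\beta$ under $\omega'$.

\begin{claim}
We have $M(\omega')\ge G(\omega)$. If $\omega$ is crowded, then $q''_k=q'_k$, and $k$ is determined by $\omega'$.
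\end{claim}
\begin{proof}
Raise each $q'_j$ to $\max\{q'_j,\alpha_j/V\}$, which is at most $\hat q_j$. This changes no price of an occupied good. Keep the seating of $R+\beta$ and seat $\alpha$ at $k$. The result is admissible under $\omega'$. Thus $q''\le\hat q$, and the utility of $\alpha$ at $q''$ is at least $V$.

Let $A=\{j:q''_j<q_j\}$. If $A\ne\emptyset$, then by Lemma~\ref{lem:hall} and~\eqref{eq:star}, at least $1+\sum_{j\in A}N_j^<(q_j)$ members of $R+\alpha$ sit in $A$ at $q''$. They use all slots available there, even counting the added one. So $\beta$ does not sit in $A$, and $\alpha$ values her bundle at most $U$. This proves $M(\omega')\ge G(\omega)$.

Now let $\omega$ be crowded, and suppose that $A=\{j:q''_j<q'_j\}$ is nonempty. The same count for $R+\beta$ shows that $k\in A$ and that $\alpha$ is not seated in $A$. The first fact makes her utility exceed $V$. The second makes the price of her seat $j$ at least $\hat q_j$, so her utility is at most $V$. This contradiction shows $q''\ge q'$.

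Hence $q''_k=q'_k$. Also, for every $j$, the number $\hat q_j$ is the maximum of $q''_j$ and the first slot cost of $j$ in $\omega'$. So $\omega'$ determines $\hat q$, and with it $k$.
\end{proof}

It remains to compare the likelihoods of $\omega$ and $\omega'$. Fix a good $j$ and drop it from the notation. The density of having exactly the slots $c_1<\dots<c_t$ in $(0,h]$ is
\[
h^{-t}\exp\Big(-\int_0^h\mu(p)\,\frac{dp}{p}\Big)\prod_{r=1}^t\big(r-1+\mu(c_r)\big).
\]
Inserting a slot at $x<h$, with $b$ slots before it, multiplies this density by
\[
\Lambda_h(x)=\frac{b+\mu(x)}{h}\prod_{r=b+1}^t\frac{r+\mu(c_r)}{r-1+\mu(c_r)}
\ \ge\ \frac{b+\mu(x)}{h}\cdot\frac{t+\mu(h)}{b+\mu(h)}
\ \ge\ \frac th\Big(\frac xh\Big)^{\lambda+1}.
\]
The first inequality uses that $\mu$ is increasing. The second uses $\mu(x)/\mu(h)\ge(x/h)^{\lambda+1}$. Therefore $\int_0^h\Lambda_h(x)\,dx\ge t/(\lambda+2)$.

For fixed $x$, the process $(\Lambda_h(x))_{h\ge x}$ is a martingale. Indeed, it equals $\Lambda_x(x)$ times the likelihood ratio of the process whose jump rate is increased by $1/p$ after $x$. Let $\tau$ be a finite stopping time. Let $\Phi(x,\omega)\ge0$ vanish for $x\ge\tau$ and depend on the slots of $j$ only up to $\tau$. Then
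\begin{equation}\label{eq:insert}
\E\sum_{x\text{ slot of }j}\Phi(x,\omega-x)=\E\int_0^\tau\Phi(x,\omega)\,\Lambda_\tau(x)\,dx .
\end{equation}
To see this, restrict $\Phi$ to $\{\tau\le h\}$ and apply the density formula. Then replace $\Lambda_h$ by $\Lambda_\tau$ by optional stopping, and let $h\to\infty$.

Take $\tau=q'_j$ and $t=N_j(\tau)$. Let $\Phi_j(x,\omega)=M(\omega+x)/(t+1)$ if $\omega$ is crowded, $k(\omega)=j$, and $x<\tau$. Let it be zero otherwise. Since $q''_j=\tau$ in the first case, $\Phi_j$ depends on the slots of $j$ only up to $\tau$.

By the claim, in any configuration at most one good $j$ contributes to the left side of~\eqref{eq:insert}, and it does so through at most $t+1$ slots. So the left sides sum to at most $\E M$. On the right side, $t\ge1$ and $M(\omega+x)\ge G(\omega)$. We obtain
\[
\E M\ge\frac{\E[G\,;\,\omega\text{ crowded}]}{2(\lambda+2)} .
\]
The claim also gives $\E M\ge\E[G\,;\,\omega\text{ not crowded}]$. Combining the two proves (ii).
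\end{proof}

To apply Lemma~\ref{lem:margin}(i), we need a lower bound on $U$.

\begin{lemma}\label{lem:large}
Suppose that $\sum_jf_j\le\kappa n$ and $\varepsilon=\ee^{-L}/(\kappa L)$ for some $L\ge1$. Then
\[
\Pr\Big[U<\frac{\varepsilon L}{8n}\sum_j\alpha_j^+\Big]\le\exp\big(-n\ee^{-L}/3\big).
\]
\end{lemma}
\begin{proof}
Let $U_0$ be the threshold in the statement, and put $p_j=\alpha_j^+/U_0$. Then $\sum_jp_j=8n/(\varepsilon L)$. If $U<U_0$, then $q_j>p_j$ whenever $p_j>0$, and Lemma~\ref{lem:hall} gives $\sum_jN_j(p_j)<n$.

The goods with $p_j<\ee^Lf_j$ contribute at most $n/(\varepsilon L)$ to $\sum_jp_j$. For every other good, count the slots up to $p_j$ that belong to families founded in $[\ee^{-L}p_j,p_j]$. Founders arrive there at rate $\varepsilon$, so this count has mean $\varepsilon Lp_j$.

The total count $X$ is compound Poisson with mean $m\ge7n$. Each family size is geometric with mean at most $\ee^L$, so $X$ has variance $v\le2\ee^Lm$. Since $\E\ee^{-\vartheta X}\le\exp(-\vartheta m+\vartheta^2v/2)$ for $\vartheta\ge0$, we get
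\[
\Pr[X\le m/2]\le\exp\big(-m^2/(8v)\big)\le\exp\big(-n\ee^{-L}/3\big).\qedhere
\]
\end{proof}

For the rare events we use a crude bound that holds for every $\omega$. Let $\underline c=\min_jc_{j,1}$ and $\bar c=\max_jc_{j,n}$.

\begin{lemma}\label{lem:crude}
Suppose that $\sum_j\alpha_j=\sum_j\beta_j=0$, and that $\|\alpha-\rho\beta\|_\infty\le D$ for some $\rho\ge0$. Then
\[
\sum_j|\alpha_j|\,|q_j-q'_j|\le6nD\,\bar c^{\,3}/\underline c^{\,2}.
\]
\end{lemma}
\begin{proof}
All prices are at most $\bar c$, so the bound is clear if $\alpha=0$ or $\rho\beta=0$. Otherwise, scaling $\beta$ does not change $q'$, and we may take $\rho=1$. Let $U'$ be the utility of $\beta$ at $q'$. Lemma~\ref{lem:compare}(i), applied in both directions, gives $|U-U'|\le D/\underline c$.

If $\alpha$ demands $j$ at $q$, then $Uq_j=\alpha_j\le U'q'_j+D$, and so $U(q_j-q'_j)\le2D\bar c/\underline c$. For any other $j$ with $q_j>q'_j$, take $k$ from Lemma~\ref{lem:compare}(ii). Then
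\[
U(q_j-q'_j)\le\frac{q_j}{q_k}\,U(q_k-q'_k)\le2D(\bar c/\underline c)^2 .
\]
Exchanging the two buyers and using $U\le U'+D/\underline c$, we get $U|q_j-q'_j|\le3D(\bar c/\underline c)^2$ for all $j$. Finally, $\sum_j|\alpha_j|=2\sum_j\alpha_j^+\le2nU\bar c$.
\end{proof}

\section{A strategyproof and envy-free mechanism for perfect matchings}
\subsection{Model and preliminaries}
In this section we prove Theorem~\ref{thm:main}. We may assume that $n$ exceeds an absolute constant, since equal division handles the other cases. Set
\[
\lambda=\sqrt{\ln n},\quad s=2\lceil\ln^2n\rceil,\quad\kappa=21s^2,\quad L=1600(2\lambda+5),\quad\varepsilon=\frac{\ee^{-L}}{\kappa L}.
\]
A quantity is \emph{negligible} if it is $n^{-\omega(1)}$ uniformly over all utility profiles. We write $\poly(n)$ for a bound $n^{O(1)}$ that is uniform in the same sense.

Let $\bar u_i=\frac1n\sum_ju_{ij}$ and $a_i=(u_{ij}-\bar u_i)_{j\in\items}$. Then $a_i\cdot\one=0$ and $\|a_i\|_1\le2n\bar u_i$. A \emph{trade} is a family of vectors $z_i\in\R^\items$ with $\sum_iz_i=0$, and agent $i$ values $z_k$ at $a_i\cdot z_k$. We will construct two trades $z$ and $z'$ and output
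\begin{equation}\label{eq:output}
x_i=\frac{\one}{n}+\theta\Big(z_i+z'_i-\frac{\one\cdot(z_i+z'_i)}{n}\,\one\Big),
\end{equation}
where $\theta>0$ depends only on $n$. All rows and columns of $x$ sum to one, and
\[
u_i(x_k)=\bar u_i+\theta\,a_i\cdot(z_k+z'_k).
\]
So it suffices to prove strategyproofness and envy-freeness for $z+z'$. We choose $\theta$ in Section~\ref{sec:eff} so that $x\ge0$.

We use the following consequence of McMullen's Upper Bound Theorem~\cite{McM70}. If $r\le N$, a polyhedron in $\R^r$ given by $N$ linear inequalities has at most $2\binom{N+1}{\lfloor r/2\rfloor}$ vertices. The additional inequality accounts for cutting off an unbounded polyhedron.

\subsection{Stage I: the market trade}
The trade $z$ is defined by Algorithm~\ref{alg:market}. The vectors of one run sum to zero after averaging over the slots, so $z$ is a trade.

\begin{algorithm}[ht]
\caption{Market trade}\label{alg:market}
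\KwIn{Centered reports $(a_i)_{i\in\agents}$.}
\KwOut{The trade $z$, where $z_i$ is the expectation of the vector that $i$ receives in a run.}
Choose a uniformly random set $T$ of $s$ agents, who receive $0$. Make each other agent a \emph{buyer} or a \emph{seller} by an independent fair coin\;
Draw $w_1,\dots,w_s\in\R^\items$ such that the entries $nw_{hj}$ are independent standard Cauchy variables\;
Let $r$ be the dimension of $\spn\{a_k:k\in T\}$. Let $v_1,\dots,v_r$ be the basis of this space that is dual to $w_1,\dots,w_r$, so that $v_h\cdot w_{h'}$ is $1$ for $h=h'$ and $0$ otherwise\;
For each $j$, define the good $g_j=\chi_j-\sum_{h\le r}v_{hj}w_h$ and the floor $f_j=1+\sum_{h\le r}|v_{hj}|$\;
The run is \emph{void}, and everyone receives $0$, if the dual basis does not exist, if $\sum_jf_j>\kappa n$, if some $|w_{hj}|>n$, or if there is no seller\;
Draw slots as in Section~\ref{sec:slots}, and run the slot market among the buyers with values $\alpha_{ij}=a_i\cdot g_j$. A buyer seated at $j$ receives $g_j/q_j$\;
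Let $Y_j$ be the amount of good $j$ sold, averaged over the slots. Call seller $i$ \emph{willing for $j$} if $a_i\cdot g_j\le0$. Split $-Y_jg_j$ equally among the sellers willing for $j$, or among all sellers if none is willing\;
\end{algorithm}

For every profile, the dual basis exists almost surely. By construction, $a_k\cdot g_j=0$ for all $k\in T$. Each $v_h$ has coordinate sum zero, so $\sum_jg_j=\one$. Hence $\sum_ja_i\cdot g_j=0$ for every agent $i$.

\begin{lemma}\label{lem:goods}
A run is void with probability at most $1/10$. Except with negligible probability, every good has at least $n/200+2$ willing sellers.
\end{lemma}
\begin{proof}
Let $C$ be a standard Cauchy variable. Then $1/C$ has the same law as $C$, and $\Pr[|C|>t]\le1/t$. For a fixed vector $v$, the product $v\cdot w_h$ has the law of $\|v\|_1C/n$.

The line spanned by $v_h$ is determined by $T$ and the vectors $w_{h'}$ with $h'\ne h$. Since $v_h\cdot w_h=1$, the norm $\|v_h\|_1$ has the law of $n/|C|$. With probability at least $19/20$, all these norms are at most $20sn$, and then $\sum_jf_j\le\kappa n$. The remaining causes of a void run have total probability at most $s/n+2^{s-n}$.

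For the second statement, fix $j$, and fix $w$ such that the dual basis exists for every choice of $T$. Extend $T$ to a set $X$ of $17s$ agents by adding $16s$ agents uniformly at random. Let $E$ be the event that $a_k\cdot g_j>0$ for all $k\in X\setminus T$. On $E$, the point $(v_{1j},\dots,v_{rj})$ is a vertex of
\[
\Big\{\xi\in\R^r:\ \sum_{h\le r}(a_k\cdot w_h)\,\xi_h\le a_{kj}\ \text{ for all }k\in X\Big\},
\]
and its tight inequalities are exactly those indexed by $T$. Given $X$, there is one such polyhedron for each $r\le s$, and $T$ is a uniformly random $s$-subset of $X$. The Upper Bound Theorem gives
\[
\Pr[E]\le2(s+1)\binom{17s+1}{s/2}\Big/\binom{17s}{s}\le4(s+1)\,4^{-s}.
\]

If $T$ is such that fewer than $n/64$ agents have $a_k\cdot g_j\le0$, then $\Pr[E\mid T]\ge(49/50)^{16s}\ge2^{-s/2}$. So such sets $T$ have total probability at most $2^{-s}$, which is negligible. For every other $T$, the Chernoff bound gives $n/200+2$ willing sellers except with probability $\ee^{-\Omega(n)}$. A union bound over $j$ finishes the proof.
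\end{proof}

We record three estimates for the slots of a run that is not void. First, the first slot of a good is a founder, and $\varepsilon\kappa\le1$. So
\begin{equation}\label{eq:floor}
\Pr\big[\max_jf_j/c_{j,1}\ge y\big]\le ny^{-\lambda-1}\quad\text{for }y\ge1,
\qquad\text{and hence}\qquad
\E\max_jf_j/c_{j,1}\le2n^{1/\lambda}.
\end{equation}
Second, founders arrive at rate $\varepsilon$ above $f_j\le\kappa n$, so every fixed moment of $\bar c$ is $\poly(n)$. Together with~\eqref{eq:floor} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:moment}
\E\big[(\bar c^{\,3}/\underline c^{\,2})^2\big]\le\poly(n).
\end{equation}
Third, $\varphi_j(p)\le\varepsilon(1+\ln(1+p))$. By Lemma~\ref{lem:sales} and Jensen's inequality, $Y_j=O(\varepsilon\ln n)$. In particular, $Y_j\le1$.

\begin{lemma}\label{lem:sp}
The market trade is strategyproof.
\end{lemma}
\begin{proof}
The roles do not depend on the reports, and agents in $T$ receive $0$. An agent outside $T$ affects neither the goods nor whether the run is void. For a buyer, the statement is Lemma~\ref{lem:compare}(i).

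A seller does not affect the amounts $Y_j$. Her share of $-Y_jg_j$ is at least as large when she is willing as when she is not. So the truthful report maximizes this share when $a_i\cdot g_j\le0$, and minimizes it otherwise.
\end{proof}

\subsection{Stage II: the correcting trade}
Choose a uniformly random set $T'$ of one or two agents, each size having probability $1/2$. Let $\Pi$ be the orthogonal projection onto the complement of $\spn\{a_k:k\in T'\}$. For $k\notin T'$, let $d_k=\Pi a_k/\|\Pi a_k\|_2$, or $d_k=0$ if $\Pi a_k=0$. Let $\bar d$ be the average of these vectors.

Agents in $T'$ receive $0$, and every other agent $k$ receives $(d_k-\bar d)/n$. The trade $z'$ is the expectation of these vectors, and $\|z'_k\|_\infty\le2/n$. Define
\[
\Gamma_{i\ell}=a_i\cdot(z'_i-z'_\ell).
\]
The next lemma says that this margin is small only if $i$ and $\ell$ have nearly the same preferences over all bundles that are worthless to $T$.

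\begin{lemma}\label{lem:correct}
The correcting trade is strategyproof, and $\Gamma_{i\ell}\ge0$. Among any three agents other than $i$ and $\ell$, there is an agent $y$ such that
\[
\|a_i-\rho a_\ell-\rho'a_y\|_2\le8n^4\,\Gamma_{i\ell}\qquad\text{for some }\rho\ge0\text{ and }\rho'\in\R .
\]
\end{lemma}
\begin{proof}
For $i\notin T'$, the vector $d_i$ maximizes $a_i\cdot d$ over the unit ball in the range of $\Pi$, and it enters her own trade with a positive coefficient. This gives strategyproofness.

Let $\delta(T',k)=\|\Pi a_i\|_2-a_i\cdot d_k\ge0$. Conditioned on $T'$, the quantity $n\Gamma_{i\ell}$ equals $0$ if $i\in T'$. It equals $\delta(T',\ell)$ if $i,\ell\notin T'$. In the remaining case it equals the average of $\delta(T',k)$ over $k\notin T'$. Hence $\Gamma_{i\ell}\ge0$, and for distinct $y,k\notin\{i,\ell\}$,
\begin{equation}\label{eq:delta}
\delta(\{\ell,y\},k)\le n^4\,\Gamma_{i\ell},\qquad\delta(\{y\},\ell)\le2n^2\,\Gamma_{i\ell}.
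\end{equation}

We first find $y$ such that $a_i$ is within distance $8n^4\Gamma_{i\ell}$ of $\spn\{a_\ell,a_y\}$. Project all vectors orthogonally to $a_\ell$. If the projection of $a_i$ is zero, or is a multiple of the projection of one of the three agents, then this distance is zero. If one of the three agents, say $k$, has projection zero, then $d_k=0$, and~\eqref{eq:delta} gives the bound for any other $y$.

Otherwise, let $e$ be the unit vector along the projection of $a_i$. Up to a positive scale, the projection of each of the three agents $y$ is $\eta_ye+e_y$, with $e_y$ a unit vector orthogonal to $e$. Among three unit vectors, two have inner product at least $-1/2$. Name them so that $c=e_y\cdot e_k\ge-1/2$ and $\eta_k\le\eta_y$.

For $T'=\{\ell,y\}$, either $d_k=0$, or the angle between $\Pi a_i$ and $d_k$ has cosine
\[
\frac{\eta_k-c\eta_y}{\sqrt{(\eta_k-c\eta_y)^2+(1-c^2)(1+\eta_y^2)}}\ \le\ \frac{\sqrt3}{2}.
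\]
The inequality holds because $\eta_k-c\eta_y\le(1-c)|\eta_y|$ and $1-c^2\ge(1-c)^2/3$. Thus $\delta(T',k)\ge\|\Pi a_i\|_2/8$, and~\eqref{eq:delta} gives the required distance.

Let $\rho a_\ell+\rho'a_y$ be the closest point to $a_i$ in $\spn\{a_\ell,a_y\}$, taking $\rho=0$ if $a_\ell\in\spn\{a_y\}$. If $\rho\ge0$, we are done. If $\rho<0$, then $a_i\cdot d_\ell<0$ for $T'=\{y\}$. By~\eqref{eq:delta}, $a_i$ is then within distance $2n^2\Gamma_{i\ell}$ of $\spn\{a_y\}$, and the lemma holds with $\rho=0$.
\end{proof}

\subsection{Envy-freeness}
\begin{lemma}\label{lem:ef}
For all agents $i\ne\ell$, we have $a_i\cdot(z_\ell-z_i)\le\Gamma_{i\ell}$. Hence $z+z'$ is envy-free.
\end{lemma}
\begin{proof}
Condition on $T$, on $w$, and on the roles of all agents other than $i$ and $\ell$. We may assume that $T$ and $w$ do not make the run void. Let $R$ be the set of buyers other than $i$ and $\ell$. Put $\alpha_j=a_i\cdot g_j$ and $\beta_j=a_\ell\cdot g_j$. If $\alpha=0$, and in particular if $i\in T$, then $i$ values everyone's vector at zero. So assume $\alpha\ne0$.

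Call the conditioning \emph{regular} if every good has at least $n/200$ willing sellers other than $i$ and $\ell$. By Lemma~\ref{lem:goods}, it is irregular with negligible probability. Apply Lemma~\ref{lem:correct} to three agents of $T\setminus\{\ell\}$. Since $a_y\cdot g_j=0$ for $y\in T$, and $\|g_j\|_2\le\poly(n)$, there is $\rho\ge0$ with
\begin{equation}\label{eq:close}
\|\alpha-\rho\beta\|_\infty\le\poly(n)\,\Gamma_{i\ell}.
\end{equation}
We show that the conditional envy of $i$ toward $\ell$ is always at most $\poly(n)\Gamma_{i\ell}$. We also show that it is at most a negligible multiple of $\Gamma_{i\ell}$ when the conditioning is regular. Averaging then proves the lemma.

\smallskip\noindent\textbf{Case 1:} $\ell\in T$. Then $\ell$ receives $0$, and $\beta=0$. Agent $i$ has nonnegative utility as a buyer. Under regular conditioning, she also has nonnegative utility as a seller, because she sells only goods for which she is willing. Otherwise she loses at most $\sum_j|\alpha_j|Y_j$, which is at most $\poly(n)\Gamma_{i\ell}$ by~\eqref{eq:close}.

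\smallskip\noindent\textbf{Case 2:} $\ell\notin T$. The pair $(i,\ell)$ has four equally likely combinations of roles, and we add up the envy over them. We use the notation of Section~\ref{sec:market} for the markets $R+\alpha$, $R+\beta$, and $R+\alpha+\beta$.

If both are sellers, then $i$ has no envy. Her share of good $j$ is at least that of $\ell$ when $\alpha_j\le0$, and at most that of $\ell$ when $\alpha_j>0$.

If both are buyers, the envy is $-\E M\le0$. The only exception is that the run is void when there is no other seller, which cannot happen under regular conditioning.

It remains to consider the two combinations with one buyer and one seller. By Lemma~\ref{lem:compare}(i), agent $i$ likes her own bundle as a buyer at least as much as the bundle of $\ell$ as a buyer. Let $\pi_j$ be her share of good $j$ when she is the seller, and let $\pi'_j$ be the share of $\ell$ when $\ell$ is the seller. As in the proof of Lemma~\ref{lem:sp}, $\alpha_j\pi_j\le\alpha_j\pi'_j$. By Lemma~\ref{lem:sales}, the envy in these two combinations totals at most
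\[
\sum_j\alpha_j\big(\pi_j\,\E\varphi_j(q'_j)-\pi'_j\,\E\varphi_j(q_j)\big)\ \le\ \E Z,
\qquad\text{where }
Z=\sum_j\alpha_j\pi_j\big(\varphi_j(q'_j)-\varphi_j(q_j)\big).
\]
Since $|\varphi'_j|\le1$, Lemma~\ref{lem:crude} together with~\eqref{eq:moment} and~\eqref{eq:close} gives
\begin{equation}\label{eq:Z}
(\E Z^2)^{1/2}\le\poly(n)\,\Gamma_{i\ell}.
\end{equation}
This is the bound we need for irregular conditioning.

Now let the conditioning be regular. Then $\pi_j=0$ if $\alpha_j>0$, and $\pi_j\le200/n$ otherwise. Let $\mathcal B$ be the event of Lemma~\ref{lem:large}. It has negligible probability, because $\ee^L=n^{o(1)}$. Outside $\mathcal B$, Lemma~\ref{lem:margin}(i) and the identity $\sum_j\alpha_j^-=\sum_j\alpha_j^+$ give
\[
Z\ \le\ \frac{200}{n}\cdot\frac{\varepsilon G}{U}\sum_j\alpha_j^+\ \le\ \frac{1600}{L}\,G\ =\ \frac{G}{2\lambda+5}.
\]
By Lemma~\ref{lem:margin}(ii), $\E Z\le\E M+\E[\,|Z|\,;\mathcal B\,]$. The term $\E M$ cancels against the combination in which both agents are buyers. By~\eqref{eq:Z} and the Cauchy--Schwarz inequality, the other term is a negligible multiple of $\Gamma_{i\ell}$.
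\end{proof}

\subsection{Feasibility and efficiency}\label{sec:eff}
Write $z_i=z_i^{\mathrm b}+z_i^{\mathrm s}$, according to whether $i$ is a buyer or a seller.

\begin{lemma}\label{lem:size}
There is a number $K=\ee^{O(\sqrt{\ln n})}$ such that, for every profile and every agent $i$,
\[
z_i^{\mathrm b}\ge-\frac Kn\,\one,\qquad\one\cdot z_i^{\mathrm b}\le K,\qquad\|z_i^{\mathrm s}+z'_i\|_\infty\le\frac Kn .
\]
\end{lemma}
\begin{proof}
Let $W_k$ be the sum of those $|w_{hk}|$, $h\le s$, that are at most $n$. Integrating the Cauchy density gives $\E W_k\le2s\ln n/n$. In a run that is not void, the $k$-th coordinate of $g_j-\chi_j$ is at most $f_jW_k$ in absolute value.

A buyer seated at $j$ pays a price $q_j\ge c_{j,1}$. By~\eqref{eq:floor}, the average of $f_j/q_j$ over the slots is at most $2n^{1/\lambda}=2\ee^{\sqrt{\ln n}}$. So the $k$-th coordinate of $z_i^{\mathrm b}$ is at least $-2n^{1/\lambda}\,\E W_k$, and $\one\cdot z_i^{\mathrm b}\le2n^{1/\lambda}(1+\sum_k\E W_k)$.

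For a seller, recall that $Y_j\le1$. If every good has $n/200$ willing sellers, her $k$-th coordinate is at most $\frac{200}n(1+\kappa nW_k)$ in absolute value. Otherwise it is at most $\poly(n)$, and this case has negligible probability. Finally, $\|z'_i\|_\infty\le2/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use~\eqref{eq:output} with $\theta=1/(4K)$. By Lemma~\ref{lem:size}, every coordinate of the bracket is at least $-4K/n$. So $x$ is doubly stochastic. The mechanism is strategyproof by Lemmas~\ref{lem:sp} and~\ref{lem:correct}, and envy-free by Lemma~\ref{lem:ef}.

Let $U_i=a_i\cdot z_i^{\mathrm b}\ge0$. Since $\|a_i\|_1\le2n\bar u_i$, Lemma~\ref{lem:size} gives
\begin{equation}\label{eq:utility}
u_i(x_i)\ge\bar u_i+\theta(U_i-2K\bar u_i)=\frac{\bar u_i}2+\frac{U_i}{4K}.
\end{equation}

We now construct the numbers for Lemma~\ref{lem:cert}. Let $Q_j=\E[\,q_j+f_j\,;\text{ the run is not void}\,]$. Then $Q_j\ge9/10$, and Lemma~\ref{lem:sales} gives
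\[
\sum_jQ_j\le(2\kappa+1/\varepsilon)\,n .
\]

Fix $i$ and $j$, and let $H=\max_{h\le s}|a_i\cdot w_h|$. Agent $i$ is a buyer with probability at least $0.45$. The run is void with probability at most $0.1$. By Markov's inequality, the run is not void and has $q_j+f_j>10Q_j$ with probability at most $0.1$. By the Cauchy tail bound, $H>40s\bar u_i$ with probability at most $0.05$.

So with probability at least $1/5$, agent $i$ is a buyer and none of these three events occurs. Her utility $U$ in the slot market then satisfies
\[
a_{ij}=a_i\cdot g_j+\sum_{h\le r}v_{hj}\,(a_i\cdot w_h)\le q_jU+f_jH\le10Q_j\,(U+40s\bar u_i).
\]
Her utility as a buyer is never negative, so $a_{ij}\le10Q_j(5U_i+40s\bar u_i)$. Together with~\eqref{eq:utility}, this yields
\[
u_{ij}=\bar u_i+a_{ij}\le P_j\,u_i(x_i),\qquad\text{where }P_j=O(K+s)\,Q_j .
\]
Hence Lemma~\ref{lem:cert} applies with $\gamma=O\big((K+s)(\kappa+1/\varepsilon)\big)=\ee^{O(\sqrt{\ln n})}$.
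\end{proof}

\begin{remark}
The theorem extends to $m>n$ items, with every agent assigned. If $m\le2n$, add $m-n$ dummy agents with constant utilities, and apply Lemma~\ref{lem:cert} to the real agents only. If $m\ge2n$, run the market of Proposition~\ref{prop:two} on the centered utilities, and let $y$ be its outcome. Output $x_i=\frac1m\one+\frac12\big(y_i-\frac{\one\cdot y_i}{m}\one\big)$. This is feasible, strategyproof, and envy-free. Lemma~\ref{lem:cert} applies with $P_j=2\max\{1,q_j\}$ and $\gamma=4$.
\end{remark}

\begin{remark}
The bound comes from balancing two losses. Slots below the floors cost a factor $n^{1/\lambda}$ in Lemma~\ref{lem:size}. The factor $2\lambda+5$ in Lemma~\ref{lem:margin} forces $L=\Theta(\lambda)$, which costs $\ee^{O(\lambda)}$. All other losses are polylogarithmic. We do not know whether a polylogarithmic or constant guarantee is possible when $m=n$.
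\end{remark}

\begin{thebibliography}{ILWM17}
\small
\bibitem[ACGH20]{ACGH20} R.~Abebe, R.~Cole, V.~Gkatzelis, and J.~D.~Hartline. A truthful cardinal mechanism for one-sided matching. In \emph{SODA}, 2020.
\bibitem[BE23]{BE23} C.~Basteck and L.~Ehlers. Strategy-proof and envy-free random assignment. \emph{Journal of Economic Theory}, article 105618, 2023.
\bibitem[BM01]{BM01} A.~Bogomolnaia and H.~Moulin. A new solution to the random assignment problem. \emph{Journal of Economic Theory} 100, 2001.
\bibitem[CDL+26]{CDL26} F.~Connor, M.~Dupr\'e la Tour, L.-R.~Langevin, V.~V.~Narayan, N.~Ndiaye, N.~Rahman, and A.~Vetta. Random serial dictatorship is $\sqrt2$-envy-free. arXiv:2607.03463, 2026.
\bibitem[CGG13]{CGG13} R.~Cole, V.~Gkatzelis, and G.~Goel. Mechanism design for fair division: allocating divisible items without payments. In \emph{EC}, 2013.
\bibitem[CS89]{CS89} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete \& Computational Geometry} 4, 1989.
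\bibitem[DG85]{DG85} G.~Demange and D.~Gale. The strategy structure of two-sided matching markets. \emph{Econometrica} 53, 1985.
\bibitem[EEV26]{EEV26} F.~Echenique, A.~Erlanson, and A.~Vakarova. Fairness and incentives in combinatorial assignment. arXiv:2611.31557, 2026.
\bibitem[GL79]{GL79} J.~R.~Green and J.-J.~Laffont. \emph{Incentives in Public Decision-Making}. North-Holland, 1979.
\bibitem[GTV25]{GTV25} J.~Garg, Y.~Tao, and L.~A.~V\'egh. Tight efficiency bounds for the Probabilistic Serial and related mechanisms. arXiv:2507.03359, 2025.
\bibitem[HZ79]{HZ79} A.~Hylland and R.~Zeckhauser. The efficient allocation of individuals to positions. \emph{Journal of Political Economy} 87, 1979.
\bibitem[ILWM17]{ILWM17} N.~Immorlica, B.~Lucier, E.~G.~Weyl, and J.~Mollner. Approximate efficiency in matching markets. In \emph{WINE}, 2017.
\bibitem[Ind06]{Ind06} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{Journal of the ACM} 53, 2006.
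\bibitem[Ken48]{Ken48} D.~G.~Kendall. On some modes of population growth leading to R.~A.~Fisher's logarithmic series distribution. \emph{Biometrika} 35, 1948.
\bibitem[Leo83]{Leo83} H.~B.~Leonard. Elicitation of honest preferences for the assignment of individuals to positions. \emph{Journal of Political Economy} 91, 1983.
\bibitem[McM70]{McM70} P.~McMullen. The maximum numbers of faces of a convex polytope. \emph{Mathematika} 17, 1970.
\bibitem[MT10]{MT10} D.~Mishra and D.~Talman. Characterization of the Walrasian equilibria of the assignment model. \emph{Journal of Mathematical Economics} 46, 2010.
\bibitem[MTW26]{MTW26} M.~Ma, B.~Tao, and F.~Wang. Truthful-in-expectation mechanism with constant maximin-share guarantee. arXiv:2609.35670, 2026.
\bibitem[Nes17]{Nes17} A.~S.~Nesterov. Fairness and efficiency in strategy-proof object allocation mechanisms. \emph{Journal of Economic Theory} 170, 2017.
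\bibitem[SP20]{SP20} P.~Shende and M.~Purohit. Strategy-proof and envy-free mechanisms for house allocation. arXiv:2010.16384, 2020.
\bibitem[TV24]{TV24} T.~Tr\"obst and V.~V.~Vazirani. Cardinal-utility matching markets: the quest for envy-freeness, Pareto-optimality, and efficient computability. In \emph{EC}, 2024.
\bibitem[Zho90]{Zhou90} L.~Zhou. On a conjecture by Gale about one-sided matching problems. \emph{Journal of Economic Theory} 52, 1990.
\end{thebibliography}

\end{document}
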